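\documentclass[11pt, reqno, letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[The sharp form of the (B) Theorem]{Gaussian measures of symmetric convex sets via the maximum principle: the sharp form of the (B) Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r(K)$ be the half-width of the strip having the same Gaussian measure as a symmetric convex set $K$. We prove that $\ln r$ is jointly concave under Minkowski averages and exponential dilations, and we find all cases of equality. This one inequality contains the S-inequality and strengthens both the (B) Theorem and the Gardner--Zvavitch inequality.
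\end{abstract}

\maketitle

\section{Introduction: a convex set and its strip}

The Gaussian measure of symmetric convex sets obeys three well-known laws: the S-inequality, the (B) Theorem and the dimensional Brunn--Minkowski inequality. We show that they are parts of a single sharp inequality. It is related to the (B) Theorem as Ehrhard's inequality \cite{Eh} is related to log-concavity, with strips in the role of half-spaces.

Let $\gamma$ be the standard Gaussian measure on $\R^{n}$, and let $B$ be the closed unit ball. By $\cK$ we denote the family of closed convex sets $K=-K\subset\R^{n}$ with $0<\gamma(K)<1$. A \emph{strip} is a set $\{x: |x\cdot u|\le r\}$, where $|u|=1$ and $r>0$. Put
\begin{align*}
\varphi(r)=\frac{e^{-r^{2}/2}}{\sqrt{2\pi}},\qquad \Psi(r)=\int_{-r}^{r}\varphi(y)\,dy,\qquad r(K)=\Psi^{-1}(\gamma(K)),
\end{align*}
with the convention $r(\R^{n})=\infty$. Our main result is the following.

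\begin{theorem}\label{main}
Let $K_{0},K_{1}\in\cK$, $t_{0},t_{1}>0$ and $0<\lambda<1$. Then
\begin{align}\label{mainineq}
r\Big(t_{0}^{1-\lambda}t_{1}^{\lambda}\big((1-\lambda)K_{0}+\lambda K_{1}\big)\Big)\ \ge\ r(t_{0}K_{0})^{1-\lambda}\,r(t_{1}K_{1})^{\lambda}.
\end{align}
Equality holds if and only if $K_{0}=K_{1}$ and, in addition, either $t_{0}=t_{1}$ or $K_{0}$ is a strip.
\end{theorem}

Taking $K_{0}=K_{1}=K$ we see that the smooth function $\tau\mapsto\ln r(e^{\tau}K)$ is concave. Since $\ln(1-\gamma(RB))\sim -R^{2}/2$, we have
\begin{align}\label{balls}
\lim_{R\to\infty}\frac{r(RB)}{R}=1,\qquad\text{and clearly}\qquad \lim_{R\to0}\frac{r(RB)}{R^{n}}\in(0,\infty).
\end{align}
The set $K$ contains a ball, so our concave function is at least $\tau-C$ as $\tau\to+\infty$ and at least $n\tau-C$ as $\tau\to-\infty$. This bounds its slope, and we arrive at the following statement.

\begin{corollary}\label{dil}
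For $K\in\cK$ the function $\varrho(\tau)=\ln\Psi^{-1}(\gamma(e^{\tau}K))$ is concave on $\R$, and $1\le\varrho'\le n$. It is strictly concave unless $K$ is a strip.
\end{corollary}

In Section~\ref{appl} we compare Theorem~\ref{main} with the classical results. Section~\ref{laplace} contains an auxiliary inequality for convex sets without symmetry. In Section~\ref{proof} we prove \eqref{mainineq} by a maximum principle in the space of pairs of convex sets. Section~\ref{equal} treats the cases of equality, and Section~\ref{further} treats Gaussian vectors in Banach spaces.

\subsection{Three classical inequalities from one concavity property}\label{appl}

We shall use the function
\begin{align}\label{mfun}
m(r)=\frac{r\Psi'(r)}{\Psi(r)}=\left(\int_{0}^{1}e^{r^{2}(1-y^{2})/2}\,dy\right)^{-1},\qquad r>0.
\end{align}
It is decreasing and takes values in $(0,1)$. Hence $g(y)=\ln\Psi(e^{y})$, whose derivative is $m(e^{y})$, is increasing and concave.

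\subsubsection{Shepp's problem: the S-inequality}
Lata\l a and Oleszkiewicz \cite{LO} proved that among symmetric convex sets of a given Gaussian measure the strips grow most slowly under dilations:
\begin{align*}
r(tK)\ge t\,r(K),\qquad t\ge1,\quad K\in\cK.
\end{align*}
This is the first order statement $\varrho'\ge1$, to which Corollary~\ref{dil} adds the second order statement $\varrho''\le0$. We do not claim a new proof of the S-inequality, because the perimeter estimate of \cite{LO} is one of our tools, see \eqref{LO}.

\subsubsection{The \textup{(B)} Theorem and its best remainder}
Answering a question of Banaszczyk (see \cite{La}), Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} proved that $\tau\mapsto\ln\gamma(e^{\tau}K)$ is concave. Let $\gamma_{K}$ be the normalized restriction of $\gamma$ to $K$. Their theorem says that the deficit
\begin{align*}
b(K):=-\frac{d^{2}}{d\tau^{2}}\Big|_{\tau=0}\ln\gamma(e^{\tau}K)=2\int|x|^{2}\,d\gamma_{K}-\Var_{\gamma_{K}}(|x|^{2})
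\end{align*}
is nonnegative. Ivanisvili and Volberg \cite{IV} gave a semigroup proof of this fact. Herscovici, Livshyts, Rotem and Volberg \cite{HLRV} proved a stability version in terms of the inradius of $K$, with estimates depending on the dimension. The (B) property was extended to rotation invariant log-concave measures in \cite{CR}. By Saroglou's work \cite{Sa}, it follows for all even log-concave measures from the logarithmic Brunn--Minkowski inequality, a proof of which is given in the recent preprint \cite{OA}.

These results concern the logarithm of the measure, and no $K\in\cK$ has $b(K)=0$. Corollary~\ref{dil} replaces the logarithm by a function for which equality occurs at every value of the measure. In particular, it gives the smallest possible deficit in every dimension.

\begin{corollary}\label{deficit}
Let $K\in\cK$, let $r=r(K)$, and let $S$ be a strip with $\gamma(S)=\gamma(K)$. Then
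\begin{align}\label{bdef}
b(K)\ \ge\ b(S)=m(r)\big(m(r)-1+r^{2}\big)>0,
\end{align}
with $b(K)=b(S)$ only if $K$ is a strip.
\end{corollary}

\begin{proof}
We have $\ln\gamma(e^{\tau}K)=g(\varrho(\tau))$. Therefore
\begin{align*}
b(K)=-g''(\ln r)\,\varrho'(0)^{2}-g'(\ln r)\,\varrho''(0)\ge-g''(\ln r)=-rm'(r)=b(S).
\end{align*}
Equality forces $\varrho'(0)=1$. Then $\varrho'=1$ on $[0,\infty)$, so $\varrho$ is not strictly concave.
\end{proof}

\subsubsection{The Gardner--Zvavitch problem}
Gardner and Zvavitch \cite{GZ} asked whether $\gamma^{1/n}$ is concave under Minkowski averages. Kolesnikov and Livshyts \cite{KL} obtained the exponent $1/(2n)$, and Eskenazis and Moschidis \cite{EM} obtained the exponent $1/n$ for symmetric convex sets. Refinements were found by Livshyts \cite{Li}. The literal analogue of Ehrhard's inequality, that is, concavity of $r$ itself, fails for small balls when $n\ge2$. It becomes true after taking the $n$-th root.

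\begin{corollary}\label{dimBM}
If $K,L\in\cK$, $p,q>0$ and $p+q=1$, then
\begin{align}\label{dim}
\Psi^{-1}\big(\gamma(pK+qL)\big)^{1/n}\ \ge\ p\,\Psi^{-1}(\gamma(K))^{1/n}+q\,\Psi^{-1}(\gamma(L))^{1/n}.
\end{align}
\end{corollary}

\begin{proof}
We may assume that $pK+qL\ne\R^{n}$. For $\lambda\in(0,1)$ take $t_{0}=(1-\lambda)/p$, $t_{1}=\lambda/q$, $K_{0}=K/t_{0}$ and $K_{1}=L/t_{1}$. By the arithmetic-geometric mean inequality $T=t_{0}^{1-\lambda}t_{1}^{\lambda}\ge1$. Using $\varrho'\le n$ and then \eqref{mainineq} we get
\begin{align*}
r(pK+qL)^{1/n}\ge\frac{r(T(pK+qL))^{1/n}}{T}\ge\left(\frac{p\,r(K)^{1/n}}{1-\lambda}\right)^{1-\lambda}\left(\frac{q\,r(L)^{1/n}}{\lambda}\right)^{\lambda}.
\end{align*}
It remains to choose $\lambda$ so that the last two fractions are equal.
\end{proof}

By \eqref{balls} the exponent $1/n$ cannot be increased. The function $f(x)=\Psi(x^{n})^{1/n}$ is increasing and concave, since $f'(x)=m(x^{n})\cdot f(x)/x$ is a product of two positive decreasing functions. Applying $f$ to \eqref{dim} we recover the theorem of \cite{EM}.

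\subsubsection{Concluding remarks}
The proof of Theorem~\ref{main} studies a pair of sets for which \eqref{mainineq} would fail by the largest amount. We estimate one and the same second difference of $r^{2}$ in two ways. Parallel sets and the mean curvature flow bound it from above, and cutting off small caps bounds it from below. The two bounds are compatible only if there is no failure.

Maximizing a defect of concavity goes back to Korevaar \cite{Ko}. Testing an extremal set with its parallel sets is the device of Bavard and Pansu \cite{BP}. Maximum principles along the heat flow were used for Gaussian inequalities in \cite{Bo, IV}; here the maximum is taken over sets.

We do not know whether \eqref{mainineq} remains true for the logarithmic Minkowski combination in place of the usual one. That statement would contain the main theorem of \cite{OA}, which we neither use nor reprove. Nor does \eqref{dim} settle the conjecture of \cite{Li} on the best function for Minkowski averages alone.

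\section{Sets without symmetry: an inequality for Laplace transforms}\label{laplace}

The following notation is used in Sections~\ref{laplace}--\ref{equal}. The index $i$ runs over $\{0,\frac12,1\}$. Given $\delta\ge0$ and convex sets $K_{0},K_{1}$, put
\begin{align*}
K_{1/2}=\frac{K_{0}+K_{1}}{2},\qquad t_{i}=e^{(2i-1)\delta},\qquad \psi_{i}(x)=\frac{t_{i}^{n}}{(2\pi)^{n/2}}\,e^{-t_{i}^{2}|x|^{2}/2},
\end{align*}
so that $\gamma(t_{i}A)=\int_{A}\psi_{i}$. For any quantity $y_{i}$ we denote its second difference by
\begin{align*}
[y_{i}]=\frac{y_{0}+y_{1}}{2}-y_{1/2}.
\end{align*}
For vectors or numbers $x,y$ we set
\begin{align*}
Q(x,y)=\frac{t_{0}^{2}|x|^{2}+t_{1}^{2}|y|^{2}}{2}-\left|\frac{x+y}{2}\right|^{2}.
\end{align*}
A \emph{convex body} is a compact convex set with nonempty interior.

\begin{theorem}\label{lap}
Let $K_{0},K_{1}$ be closed convex sets with nonempty interiors, not necessarily symmetric. Put $Z_{i}(\theta)=\int_{K_{i}}e^{\theta\cdot x}\psi_{i}(x)\,dx$. Then for all $\theta\in\R^{n}$
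\begin{align}\label{lapineq}
Q\big(\nabla\ln Z_{0}(\theta),\nabla\ln Z_{1}(\theta)\big)\le-2\,[\ln Z_{i}(\theta)].
\end{align}
\end{theorem}

The proof is the $L^{2}$ argument of \cite{CFM}, carried out with an additional convex parameter as in \cite{KL, EM}, and with the barycenters kept track of. For related inequalities in which centering replaces symmetry see \cite{NT}.

\begin{proof}
The set $\mathcal{C}=\{(s,x): 0\le s\le1,\ x\in(1-s)K_{0}+sK_{1}\}$ is convex. By exhaustion we may assume that $K_{0},K_{1}$, and hence $\mathcal{C}$, are compact. Let $V$ be the function $j\cdot\mathrm{dist}(\cdot,\mathcal{C})$ on $\R^{1+n}$, mollified at scale $j^{-2}$. It is smooth, convex and nonnegative, and its derivatives of positive order are bounded. Moreover, $e^{-V}$ tends pointwise to the indicator of $\mathcal{C}$ as $j\to\infty$. Since $t_{0}t_{1}=1$, the constant factors in $\psi_{i}$ cancel in \eqref{lapineq}. By dominated convergence it is thus enough to prove \eqref{lapineq} for
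\begin{align*}
Z_{s}(\theta)=\int_{\R^{n}}e^{\theta\cdot x-t_{s}^{2}|x|^{2}/2-V(s,x)}\,dx,\qquad t_{s}=e^{(2s-1)\delta}.
\end{align*}

Fix $\theta$. Let $b_{0}=\nabla\ln Z_{0}(\theta)$, $b_{1}=\nabla\ln Z_{1}(\theta)$ and $b_{s}=(1-s)b_{0}+sb_{1}$. The function $W(s,y)=V(s,y+b_{s})$ is jointly convex. Consider
\begin{align}\label{Gdef}
G(s)=\min_{\xi}\ \ln\int e^{\xi\cdot y-t_{s}^{2}|y|^{2}/2-W(s,y)}\,dy=\min_{\theta'}\big(\ln Z_{s}(\theta')-\theta'\cdot b_{s}\big)+\frac{t_{s}^{2}|b_{s}|^{2}}{2}.
\end{align}
The two expressions agree by the substitution $x=y+b_{s}$, $\theta'=\xi+t_{s}^{2}b_{s}$. For $s=0$ and $s=1$ the second minimum is attained at $\theta'=\theta$, and for $s=\frac12$ it is at most the value at $\theta$. Hence \eqref{lapineq} will follow once we show that $G$ is concave.

The function of $\xi$ in \eqref{Gdef} is coercive and has positive definite Hessian. So its minimizer depends smoothly on $s$, and $G$ is smooth. Fix $s_{*}$, let $\xi_{*}$ be the corresponding minimizer, write $t=t_{s_{*}}$, and put
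\begin{align*}
U(s,y)=\frac{t_{s}^{2}|y|^{2}}{2}+W(s,y)-\xi_{*}\cdot y.
\end{align*}
Let $\E$ and $\Var$ refer to the probability measure proportional to $e^{-U(s_{*},y)}dy$. Minimality of $\xi_{*}$ means that $\E\,y=0$. The function $s\mapsto\ln\int e^{-U(s,y)}dy$ touches $G$ from above at $s_{*}$, whence
\begin{align*}
G''(s_{*})\le\Var(\partial_{s}U)-\E\,\partial_{s}^{2}U,\qquad \partial_{s}U=2\delta t^{2}|y|^{2}+\partial_{s}W,\qquad \partial_{s}^{2}U=8\delta^{2}t^{2}|y|^{2}+\partial_{s}^{2}W.
\end{align*}
Let $L=\Delta-\nabla U\cdot\nabla$. The functions $Lf$ with $f\in C_{0}^{\infty}(\R^{n})$ are dense among the $L^{2}$ functions of mean zero (see \cite{CFM}). Integration by parts and Bochner's formula therefore give
\begin{align*}
\Var(\partial_{s}U)=\sup_{f\in C_{0}^{\infty}}\E\Big(2\nabla\partial_{s}U\cdot\nabla f-\|\Hess f\|_{HS}^{2}-t^{2}|\nabla f|^{2}-\Hess_{y}W\,\nabla f\cdot\nabla f\Big).
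\end{align*}
By joint convexity, $2\nabla\partial_{s}W\cdot\nabla f-\Hess_{y}W\,\nabla f\cdot\nabla f\le\partial_{s}^{2}W$. Put $\zeta=\nabla f-\E\nabla f$. Since $\Hess_{y}U\ge t^{2}\,Id$, the Poincar\'e inequality (see \cite{BGL}) applied to the partial derivatives of $f$ gives $\E\|\Hess f\|_{HS}^{2}\ge t^{2}\,\E|\zeta|^{2}$. Also $\E|\nabla f|^{2}\ge\E|\zeta|^{2}$, and $\E\,y\cdot\nabla f=\E\,y\cdot\zeta$. Altogether
\begin{align*}
G''(s_{*})\le t^{2}\sup_{f}\E\big(8\delta\,y\cdot\zeta-2|\zeta|^{2}-8\delta^{2}|y|^{2}\big)=-2t^{2}\inf_{f}\E|\zeta-2\delta y|^{2}\le0.
\end{align*}
Thus $G$ is concave.
\end{proof}

For symmetric sets both gradients in \eqref{lapineq} vanish at $\theta=0$, and so
\begin{align}\label{logver}
[\ln\gamma(t_{i}K_{i})]\le0\qquad\text{for all}\quad K_{0},K_{1}\in\cK.
\end{align}

\section{The maximum principle. The proof of inequality \eqref{mainineq}}\label{proof}

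Write $v_{i}=\gamma(t_{i}K_{i})$, $r_{i}=\Psi^{-1}(v_{i})$ and $F=\ln\Psi^{-1}$. Then
\begin{align}\label{Fder}
c_{i}:=F'(v_{i})=\frac{1}{2r_{i}\varphi(r_{i})},\qquad F''(v_{i})=(r_{i}^{2}-1)\,c_{i}^{2}.
\end{align}
Consider the defect
\begin{align*}
\cD(K_{0},K_{1},\delta)=[F(v_{i})]=[\ln r_{i}],
\end{align*}
which equals $-\infty$ if $K_{1/2}=\R^{n}$. We shall prove that
\begin{align}\label{goal}
\cD\le0\quad\text{on}\quad\cK\times\cK\times[0,\delta_{0}]\quad\text{for every}\quad\delta_{0}>0.
\end{align}
After rescaling the sets and possibly interchanging them, this is \eqref{mainineq} with $\lambda=\frac12$. For convex bodies the logarithm of the left side of \eqref{mainineq} is then a continuous midpoint concave function of $\lambda\in[0,1]$, hence concave. Unbounded sets are handled by intersecting them with large balls. So \eqref{goal} implies \eqref{mainineq}.

\subsection{Tools}
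Let $K$ be a symmetric convex body in $\R^{n}$, $n\ge2$, with support function $h_{K}$ on $S^{n-1}$, and let $\psi$ be one of the densities $\psi_{i}$. Denote by $S_{K}^{\psi}$ the image of the measure $\psi\,d\mathcal{H}^{n-1}|_{\partial K}$ under the Gauss map, and by $|S_{K}^{\psi}|$ its total mass. We use four known results.

\smallskip
(T1) \emph{The variational formula} \cite{HXZ}. If $f\in C(S^{n-1})$ and $K^{\eps f}=\{x: x\cdot u\le h_{K}(u)+\eps f(u)\text{ for all }u\in S^{n-1}\}$, then $\frac{d}{d\eps}\big|_{\eps=0}\int_{K^{\eps f}}\psi=\int f\,dS_{K}^{\psi}$.

\smallskip
(T2) \emph{The perimeter estimate} \cite[Theorem 3]{LO}. If $\gamma^{+}(K)$ is the Gaussian perimeter of $K$, then
\begin{align}\label{LO}
\gamma^{+}(K)\cdot\min_{S^{n-1}}h_{K}\ \ge\ 2\,r(K)\,\varphi(r(K)).
\end{align}

(T3) \emph{Curvature measures} \cite[Section 4.2]{Sch}. To every convex body $K$ corresponds a finite measure $H_{K}$ on $\partial K$. For smooth $K$ it equals $H\,d\mathcal{H}^{n-1}|_{\partial K}$, where $H$ is the sum of the principal curvatures. Both $H_{K}$ and $\mathcal{H}^{n-1}|_{\partial K}$ are weakly continuous in $K$ for the Hausdorff metric.

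\smallskip
(T4) \emph{Mean curvature flow} \cite{GH, Hu}. A smooth convex body with positive curvature stays smooth with positive curvature under this flow until it shrinks to a point. Its support function satisfies $\partial_{\sigma}h=-\Tr\,(\nabla^{2}h+h\,Id)^{-1}$ on $S^{n-1}$. The flow preserves inclusions and symmetry.

\subsection{The extremal pair}

\begin{lemma}\label{exist}
If the supremum of $\cD$ over $\cK\times\cK\times[0,\delta_{0}]$ is positive, then it is attained.
\end{lemma}

\begin{proof}
A set $L\in\cK$ lies in a strip whose half-width is the inradius of $L$. Hence
\begin{align}\label{inrad}
r(L)B\subset L.
\end{align}
For fixed $t\in(0,1)$ we have $r(tL)\ge c(n,t)\,r(L)$ with $c(n,t)>0$. For large $r(L)$ this follows from \eqref{inrad} and \eqref{balls}, and for bounded $r(L)$ from $\gamma(tL)\ge t^{n}\gamma(L)$. Since $K_{1/2}$ contains $K_{0}/2$ and $K_{1}/2$, we get $r_{1/2}\ge c(n,\delta_{0})\max(r_{0},r_{1})$.

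Take a maximizing sequence along which $\cD$ stays above a positive constant. By the last estimate, $r_{0}/r_{1}$ is bounded away from $0$ and $\infty$. We exclude two degenerations, along any subsequence.

If $r_{0},r_{1}\to\infty$, then by \eqref{inrad} the set $K_{1/2}$ contains the ball of radius $\frac12(r_{0}/t_{0}+r_{1}/t_{1})\ge\sqrt{r_{0}r_{1}}$. So \eqref{balls} gives $\limsup\cD\le0$.

If $r_{0},r_{1}\to0$, then also $r_{1/2}\to0$, because $\cD>0$. Hence $r_{i}/v_{i}\to\sqrt{\pi/2}$ for each $i$, and \eqref{logver} gives $\limsup\cD\le0$.

Thus $r_{0},r_{1}$ stay in a compact subset of $(0,\infty)$, and $K_{0},K_{1}$ contain a fixed ball. By Blaschke's selection theorem we may assume that $\delta$ converges and that $K_{0},K_{1}$ converge locally in the Hausdorff metric. The numbers $v_{0},v_{1}$ converge to the corresponding measures of the limits, so the limits lie in $\cK$. Every interior point of the average of the limits eventually lies in $K_{1/2}$, so the measure of this average is at most $\liminf v_{1/2}$. Therefore the limit is a maximizer.
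\end{proof}

\emph{In the rest of this section $(K_{0},K_{1},\delta)$ is a maximizer of $\cD$ over $\cK\times\cK\times[0,\delta_{0}]$, and $\cD\ge0$ denotes the maximal value.} We shall show that $\cD\le0$. By Lemma~\ref{exist} this proves \eqref{goal}.

First we reduce to bounded sets. Each set in $\cK$ is the sum of a compact set and a linear subspace. Let $E$ be the sum of the two subspaces corresponding to $K_{0}$ and $K_{1}$. Replacing $K_{0},K_{1}$ by $K_{0}+E,K_{1}+E$ does not change $K_{1/2}\ne\R^{n}$, and it strictly increases the measure of any set that does change. By maximality both sets are cylinders along $E$. Their sections by $E^{\perp}$ are convex bodies, and they form a maximizer of the same problem in $E^{\perp}$.

So we may assume that $K_{0},K_{1}$ are convex bodies. We write $h_{i}=h_{K_{i}}$. If $n=1$, then
\begin{align}\label{oned}
\cD=\ln\sqrt{h_{0}h_{1}}-\ln\frac{h_{0}+h_{1}}{2}\le0.
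\end{align}
From now on $n\ge2$.

\subsection{The first variation}
Let $f$ be even and continuous on $S^{n-1}$. The average of $K_{0}^{\eps f}$ and $K_{1}$ is contained in $K_{1/2}^{\eps f/2}$. Hence the function
\begin{align*}
\eps\mapsto\frac12F\Big(\int_{K_{0}^{\eps f}}\psi_{0}\Big)+\frac12F(v_{1})-F\Big(\int_{K_{1/2}^{\eps f/2}}\psi_{1/2}\Big)
\end{align*}
is at most $\cD$ for small $|\eps|$, and it equals $\cD$ at $\eps=0$. The same holds with the indices $0$ and $1$ interchanged. By (T1) the three even measures $c_{i}S_{K_{i}}^{\psi_{i}}$ coincide. Thus there are a number $w>0$ and a probability measure $\mu$ on the sphere such that
\begin{align}\label{EL}
c_{i}\,S_{K_{i}}^{\psi_{i}}=\frac{\mu}{w},\qquad i=0,\tfrac12,1.
\end{align}
We have $\gamma^{+}(t_{i}K_{i})=|S_{K_{i}}^{\psi_{i}}|/t_{i}$. So \eqref{LO}, applied to $t_{i}K_{i}$, takes the form
\begin{align}\label{hw}
h_{i}\ge w\quad\text{on}\quad S^{n-1}.
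\end{align}
Put $\bar h_{i}=\int h_{i}\,d\mu$. By (T1) with $f=h_{i}$ we have
\begin{align}\label{slope}
\frac{d}{d\tau}\Big|_{\tau=0}\ln r(e^{\tau}t_{i}K_{i})=\frac{\bar h_{i}}{w}.
\end{align}
Hence the derivative of the defect in $\delta$ equals $(\bar h_{1}-\bar h_{0})/(2w)$. If $\delta>0$, then it is nonnegative by maximality. If $\delta=0$, then we are free to interchange $K_{0}$ and $K_{1}$. In both cases we may assume that
\begin{align}\label{order}
\bar h_{1}\ge\bar h_{0}.
\end{align}

\subsection{Parallel sets and the mean curvature flow}

\begin{lemma}\label{upper}
At the maximizer $[r_{i}^{2}]\le w\,[t_{i}^{2}\bar h_{i}]$.
\end{lemma}

\begin{proof}
Put $\eta_{i}=c_{i}\int\psi_{i}\,dH_{K_{i}}$. For a smooth convex body $K$ and $\sigma\ge0$ we have
\begin{align*}
\frac{d}{d\sigma}\int_{K+\sigma B}\psi=\int_{\partial(K+\sigma B)}\psi\,d\mathcal{H}^{n-1},\qquad \frac{d^{2}}{d\sigma^{2}}\int_{K+\sigma B}\psi=\int\psi\,dH_{K+\sigma B}+\int_{K+\sigma B}\Delta\psi.
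\end{align*}
By (T3) the right sides are continuous in $(K,\sigma)$, so these formulas hold for all convex bodies. The divergence theorem gives $\int_{K_{i}}\Delta\psi_{i}=-t_{i}^{2}\int h_{i}\,dS_{K_{i}}^{\psi_{i}}$. Using \eqref{Fder} and \eqref{EL} we find, as $\sigma\downarrow0$,
\begin{align*}
F\Big(\int_{K_{i}+\sigma B}\psi_{i}\Big)=F(v_{i})+\frac{\sigma}{w}+\frac{\sigma^{2}}{2}\Big(\eta_{i}-\frac{t_{i}^{2}\bar h_{i}}{w}+\frac{r_{i}^{2}-1}{w^{2}}\Big)+o(\sigma^{2}).
\end{align*}
The set $K_{1/2}+\sigma B$ is the average of $K_{0}+\sigma B$ and $K_{1}+\sigma B$. So maximality yields
\begin{align}\label{second}
[\eta_{i}]-\frac{[t_{i}^{2}\bar h_{i}]}{w}+\frac{[r_{i}^{2}]}{w^{2}}\le0.
\end{align}
It remains to prove that $[\eta_{i}]\ge0$. No regularity of the extremal bodies is available, so we derive this from maximality as well.

For small $\sigma>0$ choose smooth symmetric convex bodies $A_{0},A_{1}$ with positive curvature, at Hausdorff distance at most $\sigma^{2}$ from $K_{0},K_{1}$. Their average $A_{1/2}$ has the same properties with respect to $K_{1/2}$. Let $A_{i}(s)$ be the mean curvature flow starting from $A_{i}$.

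By \eqref{hw} we have $\frac w2B\subset A_{i}$, so every point of $(1-\eps)A_{i}$ is the center of a ball of radius $\eps w/2$ contained in $A_{i}$. This ball survives under the flow for the time $\eps^{2}w^{2}/(8(n-1))$. Hence the three flows exist on $[0,\sigma]$, and there
\begin{align*}
(1-C\sqrt{\sigma})A_{i}\subset A_{i}(s)\subset A_{i}
\end{align*}
with $C$ independent of $\sigma$. By (T3) it follows that
\begin{align}\label{loss}
\int_{A_{i}(\sigma)}\psi_{i}=\int_{A_{i}}\psi_{i}-\int_{0}^{\sigma}\!\!\int\psi_{i}\,dH_{A_{i}(s)}\,ds=v_{i}-\frac{\sigma\eta_{i}}{c_{i}}+o(\sigma).
\end{align}

The function $M\mapsto\Tr M^{-1}$ is convex on positive definite matrices. Therefore the average $\tilde h$ of the support functions of $A_{0}(s)$ and $A_{1}(s)$ satisfies
\begin{align*}
\partial_{s}\tilde h\le-\Tr\,(\nabla^{2}\tilde h+\tilde h\,Id)^{-1}.
\end{align*}
The support function of $A_{1/2}(s)$ solves the corresponding equation with the same initial data. By the parabolic maximum principle, $\frac12(A_{0}(\sigma)+A_{1}(\sigma))\subset A_{1/2}(\sigma)$. Together with \eqref{loss} this gives
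\begin{align*}
\cD\ge\cD(A_{0}(\sigma),A_{1}(\sigma),\delta)\ge\Big[F\Big(\int_{A_{i}(\sigma)}\psi_{i}\Big)\Big]=\cD-\sigma[\eta_{i}]+o(\sigma).
\end{align*}
Thus $[\eta_{i}]\ge0$, and the lemma follows from \eqref{second}.
\end{proof}

\subsection{Cutting off caps}
Let $Z_{i}$ be the Laplace transforms from Theorem~\ref{lap}.

\begin{lemma}\label{caps}
At the maximizer $\displaystyle\limsup_{|\theta|\to\infty}\big(-2[\ln Z_{i}(\theta)]\big)\le[r_{i}^{2}]-2\cD$.
\end{lemma}

\begin{proof}
For $u\in S^{n-1}$ and $0<y<c_{i}v_{i}$ define the decreasing function $s_{i}(y)$ by
\begin{align*}
c_{i}\int_{K_{i}\cap\{x\cdot u>s_{i}(y)\}}\psi_{i}=y,\qquad\text{so that}\qquad c_{i}Z_{i}(Ru)=\int_{0}^{c_{i}v_{i}}e^{Rs_{i}(y)}\,dy.
\end{align*}
Let $y$ be small. Put $\bar s=\frac12(s_{0}(y)+s_{1}(y))>0$ and $y'=c_{1/2}\,\gamma(K_{1/2}\cap\{x\cdot u>\bar s\})$. The average of the symmetric bodies $K_{0}\cap\{|x\cdot u|\le s_{0}(y)\}$ and $K_{1}\cap\{|x\cdot u|\le s_{1}(y)\}$ lies in $K_{1/2}\cap\{|x\cdot u|\le\bar s\}$. By maximality,
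\begin{align*}
F(v_{1/2})-F\Big(v_{1/2}-\frac{2y'}{c_{1/2}}\Big)\le\frac12\sum_{j=0,1}\Big(F(v_{j})-F\Big(v_{j}-\frac{2y}{c_{j}}\Big)\Big)=2y+O(y^{2}).
\end{align*}
Since $F$ is smooth and $F'>0$, this gives $y'\le y+O(y^{2})$ uniformly in $u$. So for every $\eps>0$ there is $y_{0}>0$, independent of $u$, such that
\begin{align*}
s_{1/2}((1+\eps)y)\le\frac{s_{0}(y)+s_{1}(y)}{2},\qquad0<y\le y_{0}.
\end{align*}
By the Cauchy--Schwarz inequality, for $R>0$,
\begin{align}\label{CS}
\int_{0}^{y_{0}}e^{Rs_{1/2}(y)}dy\le(1+\eps)\int_{0}^{y_{0}}e^{R(s_{0}(y)+s_{1}(y))/2}dy\le(1+\eps)\sqrt{c_{0}Z_{0}(Ru)\,c_{1}Z_{1}(Ru)}.
\end{align}
The one-dimensional Gaussian density is less than $1$, so $s_{1/2}(y_{0}/2)-s_{1/2}(y_{0})\ge y_{0}/(2c_{1/2})$. Consequently the left side of \eqref{CS} equals $(1-o(1))\,c_{1/2}Z_{1/2}(Ru)$ as $R\to\infty$, uniformly in $u$. As $\eps$ is arbitrary, the upper limit in the lemma is at most $2[\ln c_{i}]$. By \eqref{Fder} we have $2[\ln c_{i}]=[r_{i}^{2}]-2[\ln r_{i}]=[r_{i}^{2}]-2\cD$.
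\end{proof}

\subsection{The choice of a direction}
For $\delta>0$ the form $Q$ is indefinite, so Theorem~\ref{lap} is useful only for a well chosen $\theta$. A direct computation shows that
\begin{align}\label{factor}
Q(x,y)=\alpha\,(y-\kappa x)\cdot(y-\kappa x+dx),
\end{align}
where
\begin{align*}
\alpha=\frac{2e^{2\delta}-1}{4}>0,\qquad\kappa=\frac{1+2\sqrt2\sinh\delta}{2e^{2\delta}-1},\qquad d=\frac{4\sqrt2\sinh\delta}{2e^{2\delta}-1}\ge0.
\end{align*}
Put $a=1-\kappa$. Since $2e^{2\delta}-2=4e^{\delta}\sinh\delta$, we have $a\ge0$, and $a>0$ if $\delta>0$.

For $R>0$ let $u_{R}\in S^{n-1}$ maximize $u\mapsto\ln Z_{1}(Ru)-\kappa\ln Z_{0}(Ru)$, and let $b_{j}=\nabla\ln Z_{j}(Ru_{R})$ for $j=0,1$. Then $b_{1}-\kappa b_{0}$ is parallel to $u_{R}$. By \eqref{factor} the tangential components drop out:
\begin{align}\label{normal}
Q(b_{0},b_{1})=Q(b_{0}\cdot u_{R},\,b_{1}\cdot u_{R}).
\end{align}
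The functions $u\mapsto R^{-1}\ln Z_{j}(Ru)$ are uniformly Lipschitz and converge to $h_{j}$ as $R\to\infty$, so they converge uniformly. Hence along a subsequence $u_{R}$ tends to a point $u_{*}$ where $h_{1}-\kappa h_{0}$ is maximal. By convexity of $\ln Z_{j}$,
\begin{align*}
\frac{\ln Z_{j}(Ru_{R})-\ln Z_{j}(0)}{R}\le b_{j}\cdot u_{R}\le h_{j}(u_{R}),
\end{align*}
and therefore $b_{j}\cdot u_{R}\to h_{j}(u_{*})$. Combining \eqref{normal}, Theorem~\ref{lap}, Lemma~\ref{caps} and Lemma~\ref{upper} we obtain
\begin{align}\label{chain1}
Q(h_{0}(u_{*}),h_{1}(u_{*}))+2\cD\ \le\ [r_{i}^{2}]\ \le\ w\,[t_{i}^{2}\bar h_{i}].
\end{align}

Now put $\ell=\bar h_{1}-\kappa\bar h_{0}$ and $\ell_{*}=h_{1}(u_{*})-\kappa h_{0}(u_{*})$. By the choice of $u_{*}$, \eqref{order} and \eqref{hw},
\begin{align}\label{ell}
\ell_{*}\ge\ell\ge a\bar h_{0}\ge aw\ge0.
\end{align}
The number $[t_{i}^{2}\bar h_{i}]$ is the value of the symmetric bilinear form of $Q$ on the pairs $(\bar h_{0},\bar h_{1})$ and $(1,1)$. Hence \eqref{factor} and \eqref{ell} give
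\begin{align*}
[t_{i}^{2}\bar h_{i}]=\frac{\alpha}{2}\big(\ell(a+d)+a(\ell+d\bar h_{0})\big)\le\alpha\ell(a+d).
\end{align*}
Using \eqref{ell} and \eqref{hw} once more, we get
\begin{align}\label{chain2}
w\,[t_{i}^{2}\bar h_{i}]\le\alpha\ell\,(aw+dw)\le\alpha\ell_{*}\big(\ell_{*}+d\,h_{0}(u_{*})\big)=Q(h_{0}(u_{*}),h_{1}(u_{*})).
\end{align}
Inequalities \eqref{chain1} and \eqref{chain2} show that $\cD\le0$. This proves \eqref{goal}, and with it \eqref{mainineq}.\hfill$\square$

\section{The cases of equality}\label{equal}

The cases listed in Theorem~\ref{main} clearly give equality. Conversely, suppose that equality holds for some $\lambda\in(0,1)$. Then $K_{0}+K_{1}\ne\R^{n}$. Applying \eqref{mainineq} to subsegments, we see that the logarithm of its left side is a finite concave function of $\lambda\in[0,1]$. It meets its chord at an interior point, so it is affine, and equality holds for $\lambda=\frac12$.

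After rescaling and possibly interchanging the sets we obtain a triple $(K_{0},K_{1},\delta)$ with $\cD=0$. By \eqref{goal} it is a maximizer, so Section~\ref{proof} applies to it. In particular, both sets are cylinders over convex bodies lying in a common subspace. If this subspace is a line, then \eqref{oned} shows that $K_{0}=K_{1}$ is a strip.

Otherwise we may assume that $K_{0},K_{1}$ are convex bodies and $n\ge2$, and all the inequalities in \eqref{chain1} and \eqref{chain2} are equalities. Recall that a convex body is the intersection of those supporting half-spaces whose normals lie in the support of its surface area measure (see \cite{Sch}). By \eqref{EL} this support equals $\operatorname{supp}\mu$ for both $K_{0}$ and $K_{1}$.

\smallskip
\emph{The case $\delta=0$.} Here $\kappa=1$ and $a=d=0$, so $\ell_{*}=0$. This means that $h_{1}\le h_{0}$. By \eqref{order} we get $h_{0}=h_{1}$ on $\operatorname{supp}\mu$, and hence $K_{0}=K_{1}$.

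\smallskip
\emph{The case $\delta>0$.} Here $\ell\ge aw>0$, and equality in \eqref{chain2} forces $\ell_{*}=\ell=aw$. Since $\ell=(\bar h_{1}-\bar h_{0})+a\bar h_{0}$, we obtain $\bar h_{0}=\bar h_{1}=w$. By \eqref{hw} we have $h_{0}=h_{1}=w$ on $\operatorname{supp}\mu$, so $K_{0}=K_{1}$. Now $aw=\ell_{*}=a\max h_{0}$, which together with \eqref{hw} gives $K_{0}=wB$.

The function $\tau\mapsto\ln r(e^{\tau}K_{0})$ is affine on $[-\delta,\delta]$, and its slope is $1$ by \eqref{slope}. Thus $r_{i}=t_{i}r_{1/2}$, and the first equality in \eqref{chain1} reads
\begin{align*}
w^{2}(\cosh2\delta-1)=r_{1/2}^{2}(\cosh2\delta-1).
\end{align*}
So the ball $wB$ has the same Gaussian measure as a strip of half-width $w$. This is impossible for $n\ge2$. The proof of Theorem~\ref{main} is complete.\hfill$\square$

\section{Further applications}\label{further}

Concavity of $\varrho$ and the bound $\varrho'\ge1$ do not involve the dimension. They therefore constrain the distribution of an arbitrary Gaussian norm.

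\begin{corollary}\label{banach}
Let $X$ be a nonzero centered Gaussian vector in a real separable Banach space, and let $\xi$ be a standard Gaussian random variable. There is an increasing convex $1$-Lipschitz function $f:\R\to\R$ such that $\ln\|X\|$ has the same distribution as $f(\ln|\xi|)$.

In particular, let $0<s_{0}<s_{1}$, and choose $c,A>0$ so that $\mathbb{P}(\|X\|\le s)=\Psi(cs^{A})$ for $s=s_{0}$ and $s=s_{1}$. Then $A\ge1$ and
\begin{align}
\mathbb{P}(\|X\|\le s)&\ge\Psi(cs^{A})\qquad\text{for}\quad s_{0}\le s\le s_{1},\nonumber\\
\mathbb{P}(\|X\|\le s)&\le\Psi(cs^{A})\qquad\text{for}\quad0<s\le s_{0}\quad\text{and for}\quad s\ge s_{1}.\label{extra}
\end{align}
\end{corollary}

\begin{proof}
Write $\|x\|=\sup_{j}|x_{j}^{*}(x)|$ with a sequence of continuous linear functionals $x_{j}^{*}$. For large $N$ we have $\mathbb{P}(\max_{j\le N}|x_{j}^{*}(X)|\le s)=\gamma(sK_{N})$, where $K_{N}\subset\R^{N}$ belongs to $\cK$. As $N\to\infty$ these probabilities decrease to $\mathbb{P}(\|X\|\le s)$, which lies in $(0,1)$ for every $s>0$. By Corollary~\ref{dil} the limit
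\begin{align*}
\varrho(\tau)=\ln\Psi^{-1}\big(\mathbb{P}(\|X\|\le e^{\tau})\big)
\end{align*}
is concave, and all its difference quotients are at least $1$. We take $f=\varrho^{-1}$. The remaining assertions compare $\varrho$ with its secant line through $\ln s_{0}$ and $\ln s_{1}$.
\end{proof}

All these estimates become equalities when $X$ is one-dimensional. The (B) Theorem gives a bound of the form \eqref{extra} with a power of $s$ on the right side, which exceeds $1$ for large $s$. The bound \eqref{extra} stays nontrivial for small balls and for large deviations alike.

\begin{thebibliography}{99}

\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Grundlehren Math. Wiss. {\bf 348}, Springer, 2014.

\bibitem{BP} C.~Bavard, P.~Pansu, \emph{Sur le volume minimal de $\R^{2}$}, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986), 479--490.

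\bibitem{Bo} C.~Borell, \emph{The Ehrhard inequality}, C. R. Math. Acad. Sci. Paris {\bf 337} (2003), 663--666.

\bibitem{CFM} D.~Cordero-Erausquin, M.~Fradelizi, B.~Maurey, \emph{The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems}, J. Funct. Anal. {\bf 214} (2004), 410--427.

\bibitem{CR} D.~Cordero-Erausquin, L.~Rotem, \emph{Improved log-concavity for rotationally invariant measures of symmetric convex sets}, Ann. Probab. {\bf 51} (2023), 987--1003.

\bibitem{Eh} A.~Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. {\bf 53} (1983), 281--301.

\bibitem{EM} A.~Eskenazis, G.~Moschidis, \emph{The dimensional Brunn--Minkowski inequality in Gauss space}, J. Funct. Anal. {\bf 280} (2021), 108914.

\bibitem{GH} M.~Gage, R.~S.~Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. {\bf 23} (1986), 69--96.

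\bibitem{GZ} R.~J.~Gardner, A.~Zvavitch, \emph{Gaussian Brunn--Minkowski inequalities}, Trans. Amer. Math. Soc. {\bf 362} (2010), 5333--5353.

\bibitem{HLRV} O.~Herscovici, G.~V.~Livshyts, L.~Rotem, A.~Volberg, \emph{Stability and the equality case in the B-theorem}, arXiv preprint (2023).

\bibitem{HXZ} Y.~Huang, D.~Xi, Y.~Zhao, \emph{The Minkowski problem in Gaussian probability space}, Adv. Math. {\bf 385} (2021), 107769.

\bibitem{Hu} G.~Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. {\bf 20} (1984), 237--266.

\bibitem{IV} P.~Ivanisvili, A.~Volberg, \emph{Isoperimetric functional inequalities via the maximum principle: the exterior differential systems approach}, arXiv:1511.06895.

\bibitem{KL} A.~V.~Kolesnikov, G.~V.~Livshyts, \emph{On the Gardner--Zvavitch conjecture: symmetry in inequalities of Brunn--Minkowski type}, Adv. Math. {\bf 384} (2021), 107689.

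\bibitem{Ko} N.~J.~Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. {\bf 32} (1983), 603--614.

\bibitem{La} R.~Lata\l a, \emph{On some inequalities for Gaussian measures}, Proceedings of the International Congress of Mathematicians, Vol. II (Beijing, 2002), 813--822.

\bibitem{LO} R.~Lata\l a, K.~Oleszkiewicz, \emph{Gaussian measures of dilatations of convex symmetric sets}, Ann. Probab. {\bf 27} (1999), 1922--1938.

\bibitem{Li} G.~V.~Livshyts, \emph{On a conjectural symmetric version of Ehrhard's inequality}, Trans. Amer. Math. Soc. {\bf 377} (2024).

\bibitem{NT} S.~Nakamura, H.~Tsuji, \emph{The Gaussian correlation inequality for centered convex sets and the case of equality}, arXiv:2504.04337.

\bibitem{OA} OpenAI, \emph{The logarithmic Brunn--Minkowski conjecture}, preprint, September 2026, github.com/openai/math.

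\bibitem{Sa} C.~Saroglou, \emph{More on logarithmic sums of convex bodies}, Mathematika {\bf 62} (2016), 818--841.

\bibitem{Sch} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second expanded edition, Cambridge University Press, 2014.

\end{thebibliography}
\end{document}
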